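# The eigenvector condition number of Gaussian matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The eigenvector condition number $\kappa_V$ of an $n\times n$ Gaussian matrix has been expected to grow linearly in $n$, and the best bound in the literature is $n^{3/2}$. We show that the true order is $n^{3/4}$. For complex matrices we find the limit law, and for real matrices we determine the exponent. We also settle the smoothed analysis of $\kappa_V$ under complex Gaussian noise, up to logarithms: after a perturbation of size $\gamma$, the worst case over all contractions is $n/\gamma$.

## 1. Introduction

Let $M$ be an $n\times n$ matrix with distinct eigenvalues $\lambda_i$. Write its spectral projections as $P_i=\kappa_i r_il_i^*$, where $r_i,l_i$ are unit right and left eigenvectors and $\kappa_i=\kappa(\lambda_i)=\|P_i\|$. Put
$$\kappa_{\max}=\max_i\kappa_i,\qquad \kappa_V(M)=\inf\{\|V\|\,\|V^{-1}\|:\ V^{-1}MV\text{ is diagonal}\}.$$
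The number $\kappa_V$ governs the stability of diagonalization. It also controls the least singular values of all shifts at once, since $\sigma_{\min}(M-z)\ge\operatorname{dist}(z,\operatorname{spec}M)/\kappa_V$.

Let $V_r,V_l$ be the matrices with columns $r_i$ and $l_i$. Throughout, $G$ is a real or complex Ginibre matrix, with independent standard Gaussian entries and $\mathbb E|G_{ij}|^2=1$.

### Previous results

Edelman [Ed1] found the limit law of the ordinary condition number of $G$, and Sankar, Spielman and Teng [SST] gave its smoothed analysis. To our knowledge, the best results on the two corresponding questions for $\kappa_V$ are the following.

* Banks, Kulkarni, Mukherjee and Srivastava [BKMS] proved $\kappa_V(A+\gamma G/\sqrt n)=O(n^{3/2}/\gamma)$ in probability, for complex $G$ and $\|A\|\le1$. They deduced Davies' conjecture [Da] in this form: within distance $\delta$ of $A$ there is a matrix with $\kappa_V\le4n^{3/2}(1+1/\delta)$. Such bounds underlie fast diagonalization algorithms [BGKS]. Colbrook [Co] recently gave a deterministic version with larger exponents.
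* Cipolloni, Erdős and Schröder used their analysis of $\sigma_{\min}(G-z)$ [CES1] to prove $\kappa_V(G)=O(n^{3/2}\sqrt{\log n})$ for real $G$ [CES2, §2.2]. Citing Trefethen and Embree [TE, p. 338], they record the general expectation that $\kappa_V$ grows **linearly** in $n$.
* A typical $\kappa_i$ is of order $\sqrt n$ [BD, Fy, EJ]. Bourgade and Dubach [BD] proved $\kappa_i\le n^{3/4+o(1)}$ throughout the bulk for complex $G$, and conjectured that this is optimal.
* Optimal bounds on individual inner products $|r_i^*r_j|$ are known [CEX]. Summing them gives only $\|V_r\|\le n^{1/4+o(1)}$.

### New results

Below, $C,c>0$ are absolute constants, and "whp" means with probability tending to one.

**Theorem 1 (limit law).** For complex $G$ and every $x>0$,
$$\lim_{n\to\infty}\mathbb P\big(\kappa_V(G)\le xn^{3/4}\big)=\exp\Big(-\frac4{3x^4}\Big).$$
Moreover, $\kappa_V/\kappa_{\max}\to2$ in probability.

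**Theorem 2 (both symmetry classes).** For real or complex $G$ and every $\eta>0$, whp $\|V_r\|,\|V_l\|\le n^\eta$ and
$$n^{3/4-\eta}\le\kappa_{\max}\le\kappa_V(G)\le\|V_r\|\,\|V_r^{-1}\|\le n^{3/4+\eta}.$$

Thus the linear prediction is false, whether the eigenvectors are scaled optimally or to unit length.

**Theorem 3 (smoothed analysis).** Let $G$ be complex, $n\ge2$, $\|A\|\le1$, $0<\gamma\le1$ and $M=A+\gamma G/\sqrt n$. For $t\ge1$,
$$\mathbb P\Big(\kappa_V(M)>t\,\frac{n\sqrt{\log n}}\gamma\Big)\le\frac C{t^2}+Ce^{-cn},\qquad
\mathbb P\Big(\kappa_{\max}(M)>t\,\frac{n^{3/4}}\gamma\Big)\le\frac C{t^4}+Ce^{-cn}.$$
For every $\delta\in(0,1]$ there is an $E$ with $\|E\|\le\delta$ and $\kappa_V(A+E)\le Cn\sqrt{\log n}/\delta$.

We prove this for a class of laws that need be neither Gaussian nor product measures (Proposition 9).

**Theorem 4 (sharpness).** Let $G$ be complex, $n$ large and $e^{-n^{1/9}}\le\gamma\le c$. There is an $A$ with $\|A\|\le1$ such that, with probability at least $1/2$,
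$$\kappa_V(A+\gamma G/\sqrt n)\ge\frac{c\,n}{\gamma\log^8(n/\gamma)}.$$

We do not obtain the limit law, or Theorem 3, for real noise.

The earlier bounds use the trivial estimate $\|V_r\|\le\sqrt n$. We show that the eigenvectors of $G$ split into very few almost orthogonal families. As a result, $\kappa_V$ is decided by the closest pairs of eigenvalues, whose gap $n^{-1/4}$ raises $\kappa_i$ from $n^{1/2}$ to $n^{3/4}$. Theorem 3 rests on a different observation: the least singular value estimate of [SST] survives conditioning on an eigenvector.

## 2. Tools

Let $\mathcal E=\{\|G\|\le3\sqrt n\}$, so that $\mathbb P(\mathcal E^c)\le Ce^{-cn}$. Put $g_i=\min_{j\ne i}|\lambda_i-\lambda_j|$. We write $\Gamma_k$ for a Gamma$(k,1)$ variable and $\xi$ for a standard exponential variable.

### Deterministic bounds

Taking the eigenvector matrix with columns $\sqrt{\kappa_i}\,r_i$ gives
$$\kappa_V^2\le\Big\|\sum_i\kappa_ir_ir_i^*\Big\|\,\Big\|\sum_i\kappa_il_il_i^*\Big\|.\tag{1}$$
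Conversely, $\|\sum a_iP_i\|\le\kappa_V$ whenever all $|a_i|=1$. Hence, for unit vectors $x,y$,
$$\kappa_V\ge2\kappa_{\max}-1,\qquad\kappa_V\ge\sum_i|x^*P_iy|.\tag{2}$$

### Schur decompositions

The following formulas are standard [EKS, Ed2, HKPV].

**(S1)** Let $M$ have density $p$ on $\mathbb F^{n\times n}$, where $\mathbb F=\mathbb R$ ($\beta=1$) or $\mathbb F=\mathbb C$ ($\beta=2$). For $F\ge0$,
$$\mathbb E\sum_{\lambda_i\in\mathbb F}F(M,\lambda_i)=c_{n,\beta}\int|\det(N-\lambda)|^\beta p(M)F(M,\lambda)\,dN\,db\,d\lambda\,dU,\qquad M=U\begin{pmatrix}\lambda&b^*\\0&N\end{pmatrix}U^*,$$
where $dU$ is Haar measure. In these coordinates, with $r=Ue_1$ and $\mu\in\operatorname{spec}N$, the first row of the resolvent gives
$$\kappa(\lambda)^2=1+\|b^*(N-\lambda)^{-1}\|^2,\qquad\|r^*P_\mu(M)\|=\frac{\|b^*P_\mu(N)\|}{|\mu-\lambda|}.\tag{3}$$

**(S2)** If real $G$ has an eigenvalue $z=x+iy$ with $y>0$, it is orthogonally similar to $\begin{pmatrix}D&B\\0&N\end{pmatrix}$. Here $D=D(z,\delta)$ is a real $2\times2$ matrix unitarily similar to $\begin{pmatrix}z&\delta\\0&\bar z\end{pmatrix}$, with $\delta\ge0$. The expected counting measure of $(z,\delta,B,N)$ is
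$$\frac2{\pi(n-2)!}\,\frac{y\delta}{\sqrt{\delta^2+4y^2}}\,e^{-|z|^2-\delta^2/2}\,|\det(N-z)|^2\,dx\,dy\,d\delta\;\mathbb P(dB,dN),$$
where $B,N$ have independent standard Gaussian entries under $\mathbb P$.

**(S3)** Condition on the spectrum of $G$ and order it in any way, keeping conjugate pairs together in the real case. In the corresponding complex or real Schur form, the entries above the diagonal blocks are independent standard Gaussians, independent of those blocks. In the real case, each $2\times2$ block has a parameter $\delta$ with density proportional to $\delta e^{-\delta^2/2}/\sqrt{\delta^2+4y^2}$. In particular, $\mathbb P(\delta>t)\le e^{-t^2/2}$.

### Determinantal structure

See [HKPV] for these facts. The eigenvalues of complex $G$ form a determinantal process with projection kernel
$$\mathcal K_n(z,w)=\pi^{-1}e^{-(|z|^2+|w|^2)/2}\sum_{k<n}(z\bar w)^k/k!.$$
Since $\mathcal K_n\preceq\mathcal K_\infty$, and by Fischer's inequality, the correlation functions satisfy
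$$\rho_1\le1/\pi,\qquad\rho_2(z,w)\le|z-w|^2/\pi^2,\qquad\rho_{j+k}\le\rho_j\otimes\rho_k.\tag{4}$$
Conditionally on eigenvalues at $m$ given points, the other eigenvalues form the *Palm process*. It is determinantal, and its kernel projects onto the functions in the range of $\mathcal K_n$ that vanish at those points. Its density is therefore at most $\rho_1$, with total deficit $m$.

The process with kernel $\mathcal K_\infty$ is translation invariant. By Kostlan's theorem, the process associated with $\operatorname{span}\{w^ke^{-|w|^2/2}:k\ge m\}$ has squared moduli distributed as independent $\Gamma_{m+1},\Gamma_{m+2},\dots$.

### Three quoted theorems

**Matrix Freedman inequality** [Tr, Corollary 1.3]. Let $n\times n$ martingale differences $Y_i$ satisfy $\|Y_i\|\le a$. Suppose $\sum\mathbb E[Y_iY_i^*\mid\text{past}]$ and $\sum\mathbb E[Y_i^*Y_i\mid\text{past}]$ have norm at most $v$. Then some partial sum has norm at least $t$ with probability at most $2n\exp\big(-\frac{t^2/2}{v+at/3}\big)$.

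**Local circular law** [TV, Theorem 20]. Fix $\eta>0$ and let $G$ be real. Whp, every disc $\mathcal D$ of radius $s\ge1$ centred in $D(0,4\sqrt n)$ contains $\pi^{-1}|\mathcal D\cap D(0,\sqrt n)|+O(n^\eta s)$ eigenvalues.

**Smallest gap** [LM, Corollary 1.7]. For real $G$, the smallest gap between eigenvalues in $\sqrt n\,D(i/2,1/4)$, multiplied by $n^{1/4}$, converges in law to a finite random variable.

## 3. Separated spectral subspaces are almost orthogonal

Put $L=\log^4n$. For complex $G$, a *block* is a set of one or two eigenvalues. For real $G$, a block is a real eigenvalue or a conjugate pair.

**Lemma 5.** Condition on the spectrum. Let $S_1,\dots,S_k$ be blocks at mutual distances $d_{ij}\ge L$, with spectral subspaces $E_j\subset\mathbb C^n$. With conditional probability at least $1-Ce^{-c\log^{3/2}n}$,
$$\Big\|\sum_jv_j\Big\|^2=\big(1+O(1/\log n)\big)\sum_j\|v_j\|^2\qquad\text{for all }v_j\in E_j.\tag{5}$$
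On this event, $\big\|\sum_j\sum_{\lambda_i\in S_j}r_ir_i^*\big\|\le2+o(1)$.

*Proof.* By packing, at most $C(s/L)^2$ blocks lie within distance $s\ge L$ of a given block. Hence
$$\max_j\sum_{i\ne j}d_{ij}^{-2}\le\theta:=C\log^{-7}n.\tag{6}$$

Place $S_1,\dots,S_k$ first in the Schur form. Let $T$ be the corresponding leading submatrix, with diagonal blocks $D_j$, and condition on these blocks. By (S3), outside an event of probability $ne^{-(\log n)^2/2}$, each $D_j$ is within $\log n$ of a normal matrix with the same spectrum. The map $\mathcal L_{ij}:Z\mapsto ZD_j-D_iZ$ is then within $2\log n$ of a normal map whose eigenvalues have modulus at least $d_{ij}$. So $\|\mathcal L_{ij}^{-1}\|\le2/d_{ij}$ with respect to the Frobenius norm.

Let $X=I+Y$, with $Y$ strictly block upper triangular, solve $TX=X\operatorname{diag}(D_j)$. Its $j$-th block column spans $E_j$, and
$$X_{ij}=\mathcal L_{ij}^{-1}\Big(\sum_{m>i}T_{im}X_{mj}\Big),\qquad i<j.\tag{7}$$
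Reveal the block rows of $T$ from the bottom up. Let $Y_i$ be $Y$ with all block rows except the $i$-th set to zero. The matrix $X^{(i)}=(X_{mj})_{m,j>i}$ is known before row $i$ is revealed. By (7), $Y_i$ is conditionally a centred Gaussian matrix. Write $\mathbb E_i$ for this conditional expectation.

Suppose $\|X^{(i)}\|\le2$. The matrix $(T_{im})_{m>i}X^{(i)}$ has at most two rows $w_b$. They are independent and satisfy $\mathbb E_iw_b^*w_b\preceq4I$. Each nonzero row of $Y_i$ has the form $\sum_bw_bB_b$, where $B_b$ is block diagonal and its $j$-th block has norm at most $2/d_{ij}$. Therefore
$$\mathbb E_iY_i^*Y_i\preceq64\bigoplus_{j>i}d_{ij}^{-2}I.$$
By (6), the right sides sum over $i$ to at most $64\theta I$. The matrix $\mathbb E_iY_iY_i^*$ is supported on the $i$-th diagonal block and has trace at most $128\theta$. These matrices therefore sum to at most $128\theta I$.

Put $a=\sqrt\theta\log n$ and $\widetilde Y_i=Y_i\mathbf 1\{\|X^{(i)}\|\le2,\ \|Y_i\|_F\le a\}$. By symmetry, these are martingale differences. Freedman's inequality shows that all their partial sums have norm at most $1/\log n$, except with probability $2ne^{-c\log^{3/2}n}$. By the Gaussian tail bound, the probability that $\|X^{(i)}\|\le2$ and $\|Y_i\|_F>a$ for some $i$ is at most $2ne^{-c\log^2n}$.

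Outside these events, downward induction gives $\widetilde Y_i=Y_i$ for all $i$. Thus $\|X-I\|\le1/\log n$, which implies (5).

Finally, let $\Pi_j$ be the orthogonal projection onto $E_j$. Then (5) gives $\|\sum\Pi_j\|\le1+o(1)$, while $\sum_{\lambda_i\in S_j}r_ir_i^*\preceq2\Pi_j$. ∎

**Corollary 6.** Whp, $\|V_r\|$ and $\|V_l\|$ are at most $C\log^4n$ for complex $G$. For real $G$ and any fixed $\eta>0$, they are whp at most $n^\eta$.

*Proof.* Let $\mathcal N$ be the largest number of eigenvalues in a disc of radius $L$. Partition the spectrum into blocks, using singletons in the complex case. Each block is within distance $L$ of fewer than $\mathcal N$ others. Greedy colouring splits the blocks into at most $\mathcal N$ families, each $L$-separated. Applying Lemma 5 to each family gives $\|V_r\|^2=\|\sum r_ir_i^*\|\le3\mathcal N$ whp.

In the complex case, the number of eigenvalues in a fixed disc of radius $2L$ is a sum of independent Bernoulli variables [HKPV], with mean at most $4L^2$. Chernoff's bound and a covering by $O(n)$ discs give $\mathcal N\le CL^2$ whp. In the real case, use the local circular law. For $V_l$, apply the result to $G^{\mathsf T}$. ∎

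## 4. Proof of Theorem 1

In this section $G$ is complex. We use the product formula of Bourgade and Dubach [BD] in a two-sided form.

In the Schur form $T$, normalize the left and right eigenvectors of $\lambda_j$ to have $j$-th coordinate $1$. They are supported on indices $\ge j$ and $\le j$ respectively, so $\kappa_j$ is the product of their norms. The left one, a row vector $u$, satisfies
$$u_m=(\lambda_j-\lambda_m)^{-1}\sum_{j\le a<m}u_aT_{am}\qquad(m>j).$$
Given the earlier columns, the sum is a complex Gaussian with variance $\sum_{a<m}|u_a|^2$. The right eigenvector satisfies a similar recursion in a disjoint set of entries. Therefore
$$\kappa_j^2=\prod_{m\ne j}\Big(1+\frac{\xi_{jm}}{|\lambda_j-\lambda_m|^2}\Big).\tag{8}$$
Given the spectrum, and for fixed $j$, the $\xi_{jm}$ are independent standard exponentials. Moreover, $\xi_{jm}$ depends only on the principal submatrix of $T$ with indices between $j$ and $m$.

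### Step 1. A large condition number requires a small gap

**Lemma 7.** For $0<\varepsilon\le1$ and $K>0$,
$$\mathbb P\big(\mathcal E\text{ holds and some }i\text{ has }g_i>\varepsilon,\ \kappa_i>K\big)\le Cn^{7/2}K^{-5}\varepsilon^{-1}.$$

*Proof.* Let $\phi(s)=\mathbb E(1+\xi/s)^{5/2}$ for $\varepsilon^2\le s\le36n$, and $\phi(s)=1$ otherwise. By (8) and Markov's inequality, the probability is at most
$$K^{-5}\int\rho_1(z)\;\mathbb E^z\prod_\mu\phi(|\mu-z|^2)\,d^2z,$$
where $\mathbb E^z$ refers to the Palm process at $z$.

Put $\psi=\phi(|\cdot-z|^2)-1\ge0$. The Palm expectation equals $\det(I+\sqrt\psi\,\mathcal K\sqrt\psi)$, which increases with the Palm kernel $\mathcal K$. We may therefore replace $\mathcal K$ by the Palm kernel of $\mathcal K_\infty$. Translation invariance and Kostlan's theorem bound the expectation by $\prod_{k\ge2}\mathbb E\phi(\Gamma_k)$.

Now $\phi(s)\le1+\frac5{2s}+C(s^{-2}+s^{-5/2})$. The factor $k=2$ is thus at most $C/\varepsilon$. For $k\ge3$ the factor is at most $1+\frac5{2(k-1)}+Ck^{-2}$, and for $k>100n$ it is $1+O(e^{-ck})$. The product is at most $Cn^{5/2}/\varepsilon$. Since $\int\rho_1=n$, the lemma follows. ∎

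### Step 2. Reduction to $\kappa_{\max}$

Call $\lambda_i$ *close* if $g_i\le\varepsilon:=n^{-1/4}\log^{50}n$. By Lemma 7, whp every other eigenvalue has $\kappa_i\le n^{3/4}\log^{-9}n$. Corollary 6 then gives, whp,
$$\Big\|\sum_{\text{not close}}\kappa_ir_ir_i^*\Big\|+\Big\|\sum_{\text{not close}}P_i\Big\|\le\frac{Cn^{3/4}}{\log n}.\tag{9}$$

By (4), the expected number of triples of diameter at most $2\varepsilon$ in $D(0,3\sqrt n)$ is $O(n\varepsilon^6)$. The expected number of configurations of two disjoint pairs, each of diameter at most $\varepsilon$ and within distance $L$ of each other, is $O(n\varepsilon^8L^2)$. Both tend to zero. So whp the close eigenvalues form $L$-separated pairs.

Apply Lemma 5 with these pairs as blocks. Together with (9), it gives
$$\Big\|\sum_i\kappa_ir_ir_i^*\Big\|\le(2+o(1))\kappa_{\max}+o(n^{3/4}).$$
The same holds for left eigenvectors. By (1) and (2), whp
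$$\kappa_V=(2+o(1))\kappa_{\max}+o(n^{3/4}).\tag{10}$$

Also, (5) and (9) show that whp every close pair $\lambda,\lambda'$ satisfies
$$|\kappa(\lambda)-\kappa(\lambda')|\le\|P_\lambda+P_{\lambda'}\|\le2\Big\|\sum_{\text{close}}P_i\Big\|=2\Big\|I-\sum_{\text{not close}}P_i\Big\|=o(n^{3/4}).\tag{11}$$

### Step 3. Condition numbers of several close pairs

The next lemma adapts the short-range and long-range decomposition of [BD].

**Lemma 8.** Fix distinct $\zeta_1,\dots,\zeta_k$ in the open unit disc and nonzero $h_1,\dots,h_k\in\mathbb C$. Put $z_j=\sqrt n\,\zeta_j$ and $z_j'=z_j+n^{-1/4}h_j$. Then
$$n^{k/2}\rho_{2k}(z_1,z_1',\dots,z_k,z_k')\to\prod_j|h_j|^2/\pi^2.$$
Conditionally on eigenvalues at these $2k$ points, the variables
$$\frac{|h_j|^2\,\kappa(z_j)^2}{n^{3/2}(1-|\zeta_j|^2)},\qquad1\le j\le k,$$
converge jointly in law to independent copies of $\xi/\Gamma_3$, where $\xi$ and $\Gamma_3$ are independent.

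*Proof.* Fix a large $\ell$ and let $\mathcal D_j=D(z_j,\ell)$. On these discs $\mathcal K_n=\mathcal K_\infty+O(e^{-c'n})$, and the kernel between different discs is $O(e^{-c'n})$. Here $c'>0$ depends on the $\zeta_j$. This proves the first assertion.

*Short range.* Palm correlation functions are ratios of determinants, and here the denominator is of order $n^{-k/2}$. Up to exponentially small errors, they therefore factor over the discs. The $j$-th factor is a translate of a correlation function of $\mathcal K_\infty$ conditioned at $0$ and $n^{-1/4}h_j$. As these two points merge, that Palm kernel converges to the projection onto $\operatorname{span}\{w^me^{-|w|^2/2}:m\ge2\}$.

All $m$-point correlation functions are bounded by $\pi^{-m}$. So the configurations in the discs converge to independent copies of this limiting process.

Order the Schur form so that the eigenvalues in each disc are consecutive. The exponentials in (8) that link $z_j$ to points of $\mathcal D_j$ are then independent across $j$. Consider the factors of $\kappa(z_j)^2$ coming from $\mathcal D_j$, multiplied by $|z_j-z_j'|^2$. These products converge jointly to independent copies of $\xi W_\ell$, where
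$$W_\ell=\prod_{m\ge3:\ \Gamma_m\le\ell^2}(1+\xi_m/\Gamma_m).$$

The variables $\Gamma_m/(\Gamma_m+\xi_m)$ are independent Beta$(m,1)$. Their product over $3\le m\le J$ is Beta$(3,J-2)$, and $J$ times this converges in law to $\Gamma_3$. Replacing the condition $\Gamma_m\le\ell^2$ by $m\le\ell^2$ changes $\log W_\ell$ by $O(1/\ell)$ in probability, since it affects $O(\ell)$ terms of size $O(\ell^{-2})$. Thus $\ell^{-2}W_\ell\Rightarrow1/\Gamma_3$ as $\ell\to\infty$.

*Long range.* Let $F_j$ be the logarithm of the product of the remaining factors in (8). Put $f(w)=|w-z_j|^{-2}\mathbf 1_{w\notin\mathcal D_j}$, and let $\tilde\rho\le1/\pi$ be the Palm density. We use three facts:

* $|\log(1+t)-t|\le t^2$ for $t\ge0$;
* the exponentials are independent given the spectrum;
* $\operatorname{Var}\sum_\mu f(\mu)\le\int f^2\tilde\rho\le\ell^{-2}$, since the process is determinantal with Hermitian kernel.

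Together they give $\mathbb E|F_j-\int f\tilde\rho|\le C/\ell$.

Replacing $\tilde\rho$ by $\rho_1$ changes the integral by at most $2k/\ell^2$. Replacing $\rho_1$ by $\pi^{-1}\mathbf 1_{|w|<\sqrt n}$ changes it by $o(1)$. Indeed, the difference of the densities is exponentially small within distance $c'\sqrt n$ of $z_j$, and has $L^1$ norm $o(n)$. Finally,
$$\frac1\pi\int_{|w|<\sqrt n}f(w)\,d^2w=\log\frac{n-|z_j|^2}{\ell^2}.$$
This follows in polar coordinates about $z_j$, because the two parts of any chord through $z_j$ have lengths with product $n-|z_j|^2$.

Combine the two ranges, let $n\to\infty$, and then let $\ell\to\infty$. ∎

### Step 4. The Poisson limit

The smallest gaps are known to be asymptotically Poisson [SJ]. We need a version that also records condition numbers.

Fix $x,\tau>0$. Let $Z_{x,\tau}$ count the pairs of eigenvalues $(\lambda,\lambda')$ such that

* $|\lambda|\le3\sqrt n$, $\operatorname{Re}\lambda<\operatorname{Re}\lambda'$ and $|\lambda-\lambda'|\le\tau n^{-1/4}$;
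* no third eigenvalue is within $\tau n^{-1/4}$ of either;
* $\kappa(\lambda)>xn^{3/4}$.

Such pairs are disjoint. The $k$-th factorial moment of $Z_{x,\tau}$ is therefore an integral of $\rho_{2k}$ times a Palm probability. In the variables $(\zeta_j,h_j)$ of Lemma 8, the Jacobian is $n^{k/2}$.

By (4), the integrand is bounded by $\prod|h_j|^2/\pi^2$ and tends to zero if some $|\zeta_j|>1$. The second condition has Palm probability tending to one, since the Palm density is bounded. By Lemma 8 and dominated convergence, the $k$-th factorial moment tends to $m(x,\tau)^k$, where
$$m(x,\tau)=\frac1{\pi^2}\int_{|\zeta|<1}\int_{|h|\le\tau,\ \operatorname{Re}h>0}|h|^2\,\mathbb P\Big((1-|\zeta|^2)\frac\xi{\Gamma_3}>x^2|h|^2\Big)\,d^2h\,d^2\zeta.$$
Hence $\mathbb P(Z_{x,\tau}=0)\to e^{-m(x,\tau)}$. Since $\mathbb E(\xi/\Gamma_3)^2=1$,
$$\lim_{\tau\to\infty}m(x,\tau)=\frac1{\pi^2}\cdot\frac\pi{4x^4}\int_{|\zeta|<1}(1-|\zeta|^2)^2\,d^2\zeta=\frac1{12x^4}.$$

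Let $x'<x$. Apply Lemma 7 with $\varepsilon=\tau n^{-1/4}$, and use (11) and the absence of close triples. This gives
$$\mathbb P(Z_{x',\tau}=0)-\frac C{x^5\tau}-o(1)\le\mathbb P(\kappa_{\max}\le xn^{3/4})\le\mathbb P(Z_{x,\tau}=0).$$
Letting $n\to\infty$, then $\tau\to\infty$, then $x'\uparrow x$, we obtain
$$\mathbb P(\kappa_{\max}\le xn^{3/4})\to\exp\Big(-\frac1{12x^4}\Big).$$
With (10), this proves Theorem 1. ∎

## 5. Proof of Theorem 3

Call a function $p\ge0$ on complex matrices **$\sigma$-regular** if $\log p(M)+\|M\|_F^2/\sigma^2$ is plurisubharmonic. The density of $A+\sigma G$ is $\sigma$-regular. So is the density of any matrix with independent entries of densities $e^{-U_{ab}}$, where $U_{ab}\in C^2$ and $\Delta U_{ab}\le4/\sigma^2$.

Regularity is preserved by unitary changes of basis and by fixing some of the entries. It is also preserved under multiplication by the squared norm of a holomorphic vector function. In particular, it survives the Jacobian in (S1).

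**Proposition 9.** Let $n\ge2$ and let $M$ have a $\sigma$-regular density. Then
$$\mathbb E\big[\kappa_V(M)^2;\ \|M\|\le1\big]\le\frac{Cn\log n}{\sigma^2},\qquad\mathbb P\big(\kappa_{\max}>K,\ \|M\|\le1\big)\le\frac{2n}{(\sigma K)^4}\quad(K\ge\sqrt2).$$

The tail bounds in Theorem 3 follow by applying this to $(A+\gamma G/\sqrt n)/4$. For the last assertion, choose $C_0$ with $\mathbb P(\|G\|\le C_0\sqrt n)\ge1/2$ for all $n$. Put $E=\delta G/(C_0\sqrt n)$ and apply the first bound to $(A+E)/2$.

We begin with the distance argument of [SST] and the pseudospectral area argument of [BD, BKMS], applied to a single row of the resolvent.

**Lemma 10.** Let $N$ have a $\sigma$-regular density. For every vector $b$, every $z\in\mathbb C$, $s>0$, and every Borel function $f\ge0$,
$$\mathbb P\big(\|b^*(N-z)^{-1}\|>s\big)\le\frac{\|b\|^2}{\sigma^2s^2},\tag{12}$$
$$\mathbb E\sum_{\mu\in\operatorname{spec}N}\|b^*P_\mu\|^2f(\mu)\le\frac{\|b\|^2}{\pi\sigma^2}\int_{\mathbb C}f.\tag{13}$$

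*Proof.* Let $\|E\|_F=1$. By subharmonicity, the mean of $\log p(N+tE)$ over $|t|=a$ is at least $\log p(N)-a^2/\sigma^2$. Jensen's inequality and integration in $a$ give
$$\int_{\mathbb C}p(N+tE)\,d^2t\ge\pi\sigma^2p(N).$$
So the conditional density along any complex line is at most $1/(\pi\sigma^2)$.

Assume $\|b\|=1$. Let $\nu$ be a unit vector orthogonal to $(N-z)b^\perp$, chosen as a function of $N(I-bb^*)$. Then
$$\|b^*(N-z)^{-1}\|=|\nu^*(N-z)b|^{-1}.\tag{14}$$
Conditioning on $N(I-bb^*)$ and $(I-\nu\nu^*)Nb$ leaves a complex line in direction $\nu b^*$. This proves (12).

For an open set $\Omega$, the simple poles of the resolvent give
$$\liminf_{s\to\infty}s^2\,\big|\{z\in\Omega:\|b^*(N-z)^{-1}\|>s\}\big|\ge\pi\sum_{\mu\in\Omega}\|b^*P_\mu\|^2.$$
Fatou's lemma and (12) prove (13) for $f=\mathbf 1_\Omega$. Outer regularity of Lebesgue measure extends it to all $f$. ∎

The next crude estimate keeps $\sigma$ out of the logarithm in Proposition 9. Rank-one pencils are used in a related way in [Co].

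**Lemma 11.** If $M$ has a $\sigma$-regular density, then $\mathbb E\sum_j\kappa_j^2\mathbf 1_{g_j\le\varepsilon}\le75n^5\varepsilon^2/\sigma^2$.

*Proof.* Since $\kappa_j^2=\sum_{a,b}|(P_j)_{ba}|^2$, we fix $a,b$ and condition on all entries except $t=M_{ab}$. Write $\det(z-M)=u(z)-tv(z)$, where $\deg v<\deg u=n$.

The entry $(P_j)_{ba}$ vanishes if $v(\lambda_j)=0$. Otherwise, with $f=u/v$, we have $f(\lambda_j)=t$ and $(P_j)_{ba}=1/f'(\lambda_j)$. Changing variables by $t=f(z)$ gives
$$\mathbb E_t\sum_j|(P_j)_{ba}|^2\mathbf 1_{g_j\le\varepsilon}\le\frac{|\mathcal B|}{\pi\sigma^2}.$$
Here $\mathcal B$ is the set of $z$ for which $u-f(z)v$ has another root within distance $\varepsilon$ of $z$.

The polynomials $v$ and $u'v-uv'$ have at most $3n$ zeros in total. Suppose $z$ is farther than $5n\varepsilon$ from all of them. On the closed disc of radius $\varepsilon$ about $z$ we then have $v\ne0$ and $|f''/f'|\le1/\varepsilon$. So $\operatorname{Re}(f'/f'(z))>0$ on that disc, $f$ is injective there, and $z\notin\mathcal B$.

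Thus $|\mathcal B|\le75\pi n^3\varepsilon^2$. Summing over $a,b$ finishes the proof. ∎

*Proof of Proposition 9.* Let $S=\sum\kappa_ir_ir_i^*$. Since $\kappa_i\kappa_j\le(\kappa_i^2+\kappa_j^2)/2$,
$$\|S\|^2\le\operatorname{tr}S^2=\sum_{i,j}\kappa_i\kappa_j|r_i^*r_j|^2\le\sum_{i,j}\|r_i^*P_j\|^2.$$
Put $\varepsilon=n^{-3}$. We split the last sum into three parts and take expectations on $\{\|M\|\le1\}$.

*Diagonal terms.* Summing (13) over an orthonormal basis gives
$$\mathbb E\sum_{|\lambda_j|\le1}\kappa_j^2\le n/\sigma^2.\tag{15}$$

*Terms with $0<|\lambda_i-\lambda_j|\le\varepsilon$.* By Lemma 11, these contribute at most $75n^6\varepsilon^2/\sigma^2=75/\sigma^2$.

*Remaining terms.* Apply (S1) to the sum over $i$. The event $\|M\|\le1$ implies $\|b\|\le1$ and $|\mu-\lambda|\le2$ for all $\mu\in\operatorname{spec}N$. For fixed $(U,\lambda,b)$, the weight $|\det(N-\lambda)|^2p(M)$ is $\sigma$-regular in $N$. After normalizing it, (3) and (13) give
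$$\mathbb E_N\sum_{\varepsilon<|\mu-\lambda|\le2}\|r^*P_\mu(M)\|^2\le\frac1{\pi\sigma^2}\int_{\varepsilon<|w|\le2}\frac{d^2w}{|w|^2}=\frac{2\log(2/\varepsilon)}{\sigma^2}.$$
The measure in (S1) has total mass $n$, so these terms contribute at most $2n\log(2n^3)/\sigma^2$.

The same bounds apply to $M^{\mathsf T}$, and hence to the left eigenvectors. Now (1) and the Cauchy–Schwarz inequality prove the first claim.

For the second claim, observe that by (3)
$$\kappa(\lambda)^2|\det(N-\lambda)|^2=|\det(N-\lambda)|^2+\|b^*\operatorname{adj}(N-\lambda)\|^2.$$
The weight in (S1) therefore stays $\sigma$-regular in $N$ after multiplication by $\kappa(\lambda)^2$. Applying (12) under this weight, and then (15), gives
$$\mathbb E\Big[\sum_i\kappa_i^2\mathbf 1_{\kappa_i>K};\ \|M\|\le1\Big]\le\frac1{\sigma^2(K^2-1)}\,\mathbb E\sum_{|\lambda_i|\le1}\kappa_i^2\le\frac{2n}{\sigma^4K^2}.$$
Dividing by $K^2$ completes the proof. ∎

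## 6. Proof of Theorem 4

By rescaling, it suffices to construct $A$ with $\|A\|\le2$. We place a diagonal matrix between two short Jordan blocks, which amplify its residues in a single entry of the resolvent.

**Construction.** Put $\sigma=\gamma/\sqrt n$ and $\Lambda=\log(n/\gamma)$. Let $q$ be the largest even integer at most $\sqrt n/\Lambda^4$. Let $m$ be the least integer with $4^m\ge q/(\sigma\Lambda^4)$. Set $h=1/(10\Lambda q)$ and $\omega=4^m/q^2$. For large $n$,
$$m\le\Lambda,\qquad\omega\ge1,\qquad\frac{\sigma\omega}h\le\frac{40}{\Lambda^3},\qquad4^m\ge\frac{cn}{\gamma\Lambda^8}.$$

Let $D$ be diagonal with entries $d_{ab}=\frac12+h(a+ib)$, for $1\le a,b\le q$. Define unit vectors $u,v$ by $u_{ab}=1/q$ and $v_{ab}=(-1)^a/q$. With $J$ the nilpotent $m\times m$ Jordan block, put
$$A_0=\begin{pmatrix}J&e_mu^*&0\\0&D&ve_1^*\\0&0&J\end{pmatrix},\qquad A=A_0\oplus0\in\mathbb C^{n\times n}.$$
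The off-diagonal part of $A$ is a partial isometry, so $\|A\|\le2$.

Let $x,y$ be the first and last basis vectors of the block $A_0$. Write $R=(z-A)^{-1}$ and $R_0=(z-A_0)^{-1}$. Then
$$f(z):=x^*Ry=\frac1{z^{2m}q^2}\sum_{a,b}\frac{(-1)^a}{z-d_{ab}}.$$
Since $|2d_{ab}-1|\le1/\Lambda$, the residue at each $d_{ab}$ has modulus at least $c\omega$.

On each annulus $h/4\le|z-d_{ab}|\le h/2$ we have
$$\|(z-J)^{-1}\|_F\le C2^m,\qquad\|(z-D)^{-1}\|_F\le\frac{C\Lambda}h,\qquad|u^*(z-D)^{-1}v|\le\frac{C\Lambda}{hq^2}.$$
The last bound follows by pairing adjacent terms of opposite sign. Estimating the blocks of $R_0$ gives
$$\|R_0\|_F\le C2^m+\frac{C\Lambda}h\Big(1+\frac{2^m}q+\frac{4^m}{q^2}\Big)\le\frac{C\omega\Lambda}h.$$
Consequently, on these annuli,
$$\sigma\|R\|_F\le3\gamma+C\Lambda^{-2},\qquad\sigma\|x^*R\|\,\|Ry\|\le\sigma\|R_0\|_F^2\le\frac{C\omega}{h\Lambda}.\tag{16}$$

**The residues survive the noise.** For any matrix $W$ with $\|W\|_F\le1/2$,
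$$\mathbb E|\det(I-WG)-1|^2\le\sum_{k\ge1}\|W\|_F^{2k}\le2\|W\|_F^2.\tag{17}$$
Indeed, unitary invariance reduces this to diagonal $W$. The principal minors of $G$ are orthogonal in $L^2$, and those of size $k$ have second moment $k!$.

Put $\tilde f=x^*(z-A-\sigma G)^{-1}y$, $\Phi=\det(I-\sigma RG)$ and $\Xi=\Phi\cdot(\tilde f-f)$. The matrix determinant lemma gives
$$s\,\Xi=\Phi-\det\big(I-\sigma(R+sRyx^*R)G\big)\qquad(s\in\mathbb C).$$
In particular, $\Phi$ and $\Xi$ are holomorphic on the annuli. Take $s=(4\sigma\|x^*R\|\|Ry\|)^{-1}$. Then (16) and (17) give, pointwise on the annuli,
$$\mathbb E|\Phi-1|^2\le C(\gamma+\Lambda^{-2})^2,\qquad\mathbb E|\Xi|^2\le C\Big(\frac\omega{h\Lambda}\Big)^2.$$
By the mean value inequality, the same bounds hold for the suprema over the circle $|z-d_{ab}|=3h/8$.

Call this circle *good* if $|\tilde f-f|\le C_1\omega/(h\Lambda)$ on it. For a large constant $C_1$, small $\gamma$ and large $n$, each circle is good with probability at least $3/4$. So with probability at least $1/2$, at least half of the circles are good.

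Inside a good circle, the residues $x^*P_iy$ of $\tilde f$ sum to the residue of $f$, up to an error $O(\omega/\Lambda)$. The circles bound disjoint discs. By (2),
$$\kappa_V(A+\sigma G)\ge cq^2\omega=c\,4^m.\qquad∎$$

## 7. Proof of Theorem 2

Since $V_r^{-1}=\operatorname{diag}(\kappa_i)V_l^*$, we have
$$\kappa_{\max}\le\kappa_V\le\|V_r\|\,\|V_r^{-1}\|\le\|V_r\|\,\|V_l\|\,\kappa_{\max}.$$
By Corollary 6 and Theorem 1, it remains to show that $\kappa_{\max}=n^{3/4+o(1)}$ whp for real $G$.

### Upper bound

We first prove a real substitute for the reweighting argument of Section 5.

**Lemma 12.** Let $N$ be a real Ginibre matrix of size at most $n$. Fix $z=x+iy$ with $y\ge0$ and $|z|\le3\sqrt n$. Fix a real matrix $B$ with at most two rows and $\|B\|\le3\sqrt n$, and a complex unit vector $l$. Put
$$Q=1+\|l^*B(N-z)^{-1}\|^2,\qquad H=|\det(N-z)|\sqrt Q.$$
For $k\in\{1,2\}$ and $t>0$,
$$\mathbb E\big[H^k;\ Q>t,\ \|N\|\le3\sqrt n\big]\le C\min\Big\{\sqrt{\frac nt},\ \frac{n^{3/2}}{ty}\Big\}\,\mathbb EH^k.$$

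*Proof.* We may assume $t>2$. Put $\varepsilon=6\sqrt{n/t}$. If $Q>t$, then $\|e^{\mathsf T}(N-z)^{-1}\|\ge1/\varepsilon$ for the unit direction $e$ of some row of $B$.

Fix one of these directions, and condition on $N(I-ee^{\mathsf T})$. The remaining variable $g=Ne$ is a standard Gaussian vector. By (14), the event to be estimated is
$$\|\nu^*(N-z)\|=|\nu^*g-z\nu^*e|\le\varepsilon,\tag{18}$$
where $\nu$ is now fixed.

Minors of $N-z$ are affine in $g$, so $H=\|a+\mathcal Ag\|$ for some vector $a$ and linear map $\mathcal A$. For a real unit vector $w$,
$$\mathcal Aw=\sqrt{\pi/2}\;\mathbb E\big[(a+\mathcal Ag)\operatorname{sgn}(w^{\mathsf T}g)\big],$$
so $\|\mathcal Aw\|\le2\,\mathbb EH$. Let $g_0$ be the projection of $g$ onto a subspace of dimension at most two. The triangle and Jensen inequalities give $\mathbb E[H^k\mid g_0]\le(1+2\|g_0\|)^k\,\mathbb EH^k$. Thus $g_0$ has density at most $C$ under the law weighted by $H^k$.

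Choose the phase of $\nu=\nu_1+i\nu_2$ so that the real vectors $\nu_1,\nu_2$ are orthogonal and $\|\nu_1\|\ge1/\sqrt2$. The weighted probability of (18) is then at most $C\min\{\varepsilon,\varepsilon^2/\|\nu_2\|\}$.

If $\varepsilon>y/2$, the bound $C\varepsilon$ implies both claimed estimates. Suppose $\varepsilon\le y/2$. Taking imaginary parts in (18) gives $\|y\nu_1^{\mathsf T}+\nu_2^{\mathsf T}(N-x)\|\le y/2$. When $\|N\|\le3\sqrt n$, this forces $\|\nu_2\|\ge y/(30\sqrt n)$. So the weighted probability is also at most $C\varepsilon^2\sqrt n/y$. ∎

We claim that
$$\mathbb P(\kappa_{\max}>K,\ \mathcal E)\le C\Big(\frac{n^{3/2}}{K^2}+\frac{n^3\log n}{K^4}\Big),\tag{19}$$
which gives the required upper bound.

*Real eigenvalues.* For real $x$, [SST] gives $\mathbb P(\|(G-x)^{-1}\|>s)\le C\sqrt n/s$. The proof of (13), with length in place of area, shows that $\mathbb E\sum_{\lambda_i\in[-3\sqrt n,3\sqrt n]}\kappa_i\le Cn$. By (S1) and Lemma 12 with $k=1$,
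$$\mathbb E\Big[\sum_{\lambda_i\in\mathbb R}\kappa_i\mathbf 1_{\kappa_i>K};\ \mathcal E\Big]\le\frac{Cn^{3/2}}K.$$
So real eigenvalues contribute at most $Cn^{3/2}/K^2$ to (19).

*Non-real eigenvalues.* Use (S2), and let $l$ be the unit left eigenvector of $D$ for $z$. Then $\kappa(z)^2=\big(1+\frac{\delta^2}{4y^2}\big)Q$.

For a real Ginibre matrix $G_m$ of size $m$, expansion in principal minors gives
$$\mathbb E|\det(G_m-z)|^2=m!\sum_{j\le m}|z|^{2j}/j!\le m!\,e^{|z|^2}.$$
Average over $B$ and $N$, and compare with the matrix obtained by bordering $N$ with an independent Gaussian row and column:
$$\mathbb EH^2=\mathbb E|\det(N-z)|^2+\mathbb E\|\operatorname{adj}(N-z)\|_F^2\le\mathbb E|\det(G_{n-1}-z)|^2\le(n-1)!\,e^{|z|^2}.$$
On $\{Q>t\}$ we have $|\det(N-z)|^2\le H^2/t$. Lemma 12 with $k=2$ therefore gives
$$\mathbb E\big[|\det(N-z)|^2;\ Q>t,\ \|N\|,\|B\|\le3\sqrt n\big]\le C(n-2)!\,e^{|z|^2}\,\Psi,\qquad\Psi=\min\Big\{1,\Big(\frac nt\Big)^{3/2},\frac{n^{5/2}}{t^2y}\Big\}.$$

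The event $\kappa(z)>K$ implies $Q>t$ with $t=K^2\min(1,y)^2/(1+\delta^2)$. By (S2), the contribution to (19) is at most
$$C\sqrt n\int_0^\infty e^{-\delta^2/2}\int_0^{3\sqrt n}\min(y,\delta)\,\Psi\,dy\,d\delta.$$
For $y\ge1$, the third entry of $\Psi$ gives $Cn^3K^{-4}\log n$. For $y\le1$, put $y_0^2=n(1+\delta^2)/K^2$. The first two entries bound the inner integral by
$$\int_0^\infty y\min\{1,(y_0/y)^3\}\,dy\le2y_0^2.$$
This range contributes $Cn^{3/2}/K^2$, which proves (19).

### Lower bound

Fix a small $\eta>0$. By [LM], whp there are eigenvalues $\lambda,\lambda'\in\sqrt n\,D(i/2,1/4)$ with $|\lambda-\lambda'|\le n^{-1/4}\log n$. Let $\Omega=\{\mu:n^\eta<|\mu-\lambda|\le\sqrt n/4\}$. The local circular law and summation by parts give, whp,
$$\sum_{\mu\in\Omega\cap\operatorname{spec}G}|\lambda-\mu|^{-2}=(1-2\eta)\log n+O(1).\tag{20}$$

Condition on such a spectrum. Put the blocks of $\lambda$ and $\lambda'$ first and second in the real Schur form, and condition also on all diagonal blocks $D_m$. The recursion for the left eigenvector of $\lambda$ gives, as in (8),
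$$\kappa(\lambda)^2\ge\prod_{m\ge2}(1+Z_m),\qquad Z_m=\|w_m(\lambda-D_m)^{-1}\|^2.$$
Given the earlier columns, $w_m$ is a centred Gaussian row vector with $\mathbb Ew_m^*w_m=I$. Thus $Z_m$ is conditionally a nonnegative quadratic form in real Gaussians, with mean
$$a_m=\|(\lambda-D_m)^{-1}\|_F^2\ge\sum_{\mu\in\operatorname{spec}D_m}|\lambda-\mu|^{-2}.$$
Any such form satisfies $\mathbb EZ_m^2\le3a_m^2$ and $\mathbb P(Z_m\le sa_m)\le C\sqrt s$. In particular, $Z_2\ge n^{1/2-\eta}$ whp.

For $m\ge3$, let $a_m'\le2n^{-2\eta}$ be the part of the last sum with $\mu\in\Omega$. Use $Z_m\ge(a_m'/a_m)Z_m$ and $(1+s)^{-1}\le1-s+s^2$ to get
$$\mathbb E[(1+Z_m)^{-1}\mid\text{earlier columns}]\le1-a_m'+3a_m'^2.$$
By (20), $\mathbb E\prod_{m\ge3}(1+Z_m)^{-1}=O(n^{-1+2\eta})$. Markov's inequality gives $\prod_{m\ge3}(1+Z_m)\ge n^{1-3\eta}$ whp.

Hence $\kappa_{\max}^2\ge n^{3/2-4\eta}$ whp. Since $\eta$ is arbitrary, Theorem 2 follows. ∎

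## References

[BD] P. Bourgade, G. Dubach, *The distribution of overlaps between eigenvectors of Ginibre matrices*, Probab. Theory Related Fields 177 (2020).

[BGKS] J. Banks, J. Garza-Vargas, A. Kulkarni, N. Srivastava, *Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time*, Found. Comput. Math. 23 (2023).

[BKMS] J. Banks, A. Kulkarni, S. Mukherjee, N. Srivastava, *Gaussian regularization of the pseudospectrum and Davies' conjecture*, Comm. Pure Appl. Math. 74 (2021).

[CES1] G. Cipolloni, L. Erdős, D. Schröder, *Optimal lower bound on the least singular value of the shifted Ginibre ensemble*, Probab. Math. Phys. 1 (2020).

[CES2] G. Cipolloni, L. Erdős, D. Schröder, *On the condition number of the shifted real Ginibre ensemble*, SIAM J. Matrix Anal. Appl. 43 (2022).

[CEX] G. Cipolloni, L. Erdős, Y. Xu, *Optimal decay of eigenvector overlap for non-Hermitian random matrices*, arXiv:2411.16572.

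[Co] M. J. Colbrook, *Deterministic regularisation of the nonsymmetric eigenproblem*, arXiv:2611.28614.

[Da] E. B. Davies, *Approximate diagonalization*, SIAM J. Matrix Anal. Appl. 29 (2007).

[Ed1] A. Edelman, *Eigenvalues and condition numbers of random matrices*, SIAM J. Matrix Anal. Appl. 9 (1988).

[Ed2] A. Edelman, *The probability that a random real Gaussian matrix has k real eigenvalues, related distributions, and the circular law*, J. Multivariate Anal. 60 (1997).

[EJ] L. Erdős, H. C. Ji, *Wegner estimate and upper bound on the eigenvalue condition number of non-Hermitian random matrices*, arXiv:2301.04981.

[EKS] A. Edelman, E. Kostlan, M. Shub, *How many eigenvalues of a random matrix are real?*, J. Amer. Math. Soc. 7 (1994).

[Fy] Y. V. Fyodorov, *On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles*, Comm. Math. Phys. 363 (2018).

[HKPV] J. B. Hough, M. Krishnapur, Y. Peres, B. Virág, *Zeros of Gaussian Analytic Functions and Determinantal Point Processes*, AMS, 2009.

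[LM] P. Lopatto, M. Meeker, *Smallest gaps between eigenvalues of real Gaussian matrices*, arXiv:2403.09521.

[SJ] D. Shi, Y. Jiang, *Smallest gaps between eigenvalues of random matrices with complex Ginibre, Wishart and universal unitary ensembles*, preprint, 2012.

[SST] A. Sankar, D. A. Spielman, S.-H. Teng, *Smoothed analysis of the condition numbers and growth factors of matrices*, SIAM J. Matrix Anal. Appl. 28 (2006).

[TE] L. N. Trefethen, M. Embree, *Spectra and Pseudospectra*, Princeton University Press, 2005.

[Tr] J. A. Tropp, *Freedman's inequality for matrix martingales*, Electron. Commun. Probab. 16 (2011).

[TV] T. Tao, V. Vu, *Random matrices: universality of local spectral statistics of non-Hermitian matrices*, Ann. Probab. 43 (2015).
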